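# On the Hasse principle for zero-cycles in higher dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a smooth projective variety over a number field $k$. The kernel of $CH_0(X)\to\prod_v CH_0(X_v)$ has been studied for surfaces and for certain fibrations over curves. We prove that it is finite, in any dimension, when $X$ has a zero-cycle of degree one and $A_0(X)$ vanishes over all fields of cohomological dimension at most one. This applies to conic, quadric and Severi–Brauer fibrations over $\mathbb P^n$. For smooth cubic hypersurfaces of dimension at least three with a rational point, we prove that the kernel is zero. Both results come from a form of Salberger's method that works over an arbitrary base.

## 0. Introduction.

Let $k$ be a number field and let $X$ be a smooth projective $k$-variety. Write $X_v=X\otimes_kk_v$, let $A_0(X)\subset CH_0(X)$ be the group of classes of degree zero, and put
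$$\text{Ш}\,CH_0(X)=\operatorname{Ker}\Big[CH_0(X)\to\prod_vCH_0(X_v)\Big].$$
This group measures the failure of the Hasse principle for rational equivalence.

For a geometrically rational surface, Colliot-Thélène and Sansuc predicted in 1981 [11] that it is the Tate–Shafarevich group of the Néron–Severi torus. Colliot-Thélène proved its finiteness in 1983 [7], and Salberger confirmed the prediction in 1988 [31] for conic bundles over $\mathbb P^1$. Bloch stated a general conjecture in 1990 [3], but an example of Suresh [34] shows that it gives the wrong group for conic bundles over an elliptic curve. For Severi–Brauer fibrations of squarefree index over a curve, Frossard [14] proved finiteness, and González-Avilés [16] exhibited the group as an extension of the predicted one by an explicit subgroup. There are related theorems for quadric fibrations over curves [12, 27].

These arguments apply the Merkurjev–Suslin theorem to a surface or to the function field of a curve. Later work on the fibration method [18, 35] describes the image of the above map for many varieties of any dimension, but does not address its kernel. To our knowledge, the kernel was not known to be finite for conic bundles over $\mathbb P^2$ or for cubic threefolds.

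Say that a smooth projective variety $Y$ over a field $F$ of characteristic zero has **property (P)** if $\deg\colon CH_0(Y_K)\to\mathbb Z$ is bijective for every field $K\supset F$ of cohomological dimension at most one. Our main result is the following.

**Theorem 0.1.** *Let $X$ be a smooth projective variety over a number field. If $X$ has property (P) and a zero-cycle of degree one, then $\text{Ш}\,CH_0(X)$ is finite.*

Property (P) is stable under fibrations, and this gives many examples.

**Corollary 0.2.** *Let $X=X_s\to\dots\to X_0=\operatorname{Spec}k$ be a sequence of fibrations. Assume that each generic fibre is birational to one of the following:*

1. *a homogeneous space of a connected linear group, with connected geometric stabilizers;*
2. *a smooth projective geometrically rational surface with a rational point;*
3. *a smooth cubic hypersurface of dimension at least two with a rational point.*

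*If $X$ has a zero-cycle of degree one, then $\text{Ш}\,CH_0(X)$ is finite.*

Thus the corollary applies to conic bundles, quadric bundles and Severi–Brauer fibrations of any index over $\mathbb P^n$, and to del Pezzo fibrations over $\mathbb P^n$ with a section. For cubic hypersurfaces we obtain the Hasse principle itself.

**Theorem 0.3.** *Let $X$ be a smooth cubic hypersurface of dimension at least three over a number field $k$, with $X(k)\ne\emptyset$. Then $\text{Ш}\,CH_0(X)=0$.*

**Corollary 0.4.** *Let $X$ be as in Theorem 0.3.*

(a) *If $X$ has good reduction at the primes above $2$ and $3$, then $A_0(X)$ is finite.*

(b) *If $\dim X\ge10$ and $k$ is totally imaginary, then $CH_0(X)=\mathbb Z$.*

(c) *If $X$ contains a line defined over $k$, then $A_0(X)\to\bigoplus_vA_0(X_v)$ is an isomorphism.*

The key ingredient is a fibration theorem which makes no assumption on the base. For a finite extension $L/k$ and $x\in X(L)$, let $[x]\in CH_0(X)$ denote the push-forward of $x$.

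**Theorem 0.5.** *Let $\pi\colon W\to X$ be a fibration over a number field $k$ whose generic fibre is rationally connected and has property (P). Let $U\subset X$ be a dense open set over which $\pi$ is smooth. Let $\mathcal L\subset CH_0(X)$ be the group of classes that lie in $\pi_*CH_0(W_v)$ for every $v$. Then the classes $[x]$ of the points $x\in U(L)$ whose fibre has points over all completions of $L$, for varying $L$, generate a subgroup of finite index in $\mathcal L$.*

Over a curve this is Salberger's device, as developed by Colliot-Thélène [8], Frossard [15] and Harpaz–Wittenberg [18]. The proof of Lemma 2.1 follows their method. Liang [24] treats certain rationally connected bases, under hypotheses on rational points. The new step is Lemma 2.3. It transports a rational equivalence over $k_v$ to a smooth complete intersection curve, which can then be approximated over $k$.

Theorem 0.1 follows by a generic point argument in the manner of Bloch–Srinivas [5]. Property (P) provides a tower of Severi–Brauer fibrations $W\to X$ for which $A_0(W)\to A_0(X)$ is zero. This turns a question about a kernel into a question about a cokernel.

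We do not treat all rationally connected varieties, and we do not compute the finite group of Theorem 0.1. Nor do we prove that $A_0(X)$ is always finite. Corollary 2.9 reduces that question to the $p$-primary part of $A_0(X_v)$ at the places $v\mid p$ of bad reduction.

## 1. Preliminaries.

All fields have characteristic zero and all varieties are geometrically integral. A *fibration* is a surjective morphism of smooth projective varieties with geometrically integral generic fibre. The group $CH_0$ of a smooth projective variety is a birational invariant, and it is generated by the closed points of any dense open subset. We use both facts without comment.

Let $X$ be a smooth projective variety and $\Delta\subset X$ a reduced divisor. Put $U=X\setminus\Delta$, and let $B\subset\Delta$ be a closed subset of codimension at least two in $X$.

**Definition.** A *chain* is a triple $\gamma=(C,\phi,f)$, where:

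- $C$ is a smooth projective curve, not necessarily connected;
- $\phi\colon C\to X$ maps no component of $C$ into $\Delta$;
- $f$ is an invertible rational function on $C$ which is a unit along $\phi^{-1}(\Delta)$ and takes the value $1$ on $\phi^{-1}(B)$.

Its *boundary* is $\partial\gamma=\phi_*\operatorname{div}f\in Z_0(U)$.

Chains are added by disjoint union and inverted by replacing $f$ with $1/f$. We omit $\phi$ when it is clear. We shall use the following fact.

$$\text{A zero-cycle on }U\text{ that is rationally trivial on }X\text{ is the boundary of a chain.}\tag{1}$$

This is the degree zero part of the moving lemma for the higher Chow complex with respect to $\{\Delta,B\}$ ([2], [23, Part I, Ch. II, §3.5]), once the one-dimensional simplex is identified with $\mathbb P^1\setminus\{1\}$.

A *tower* over $X$ is a sequence of fibrations $W_r\to\dots\to W_0=X$ in which each generic fibre is the Weil restriction of a Severi–Brauer variety from a finite extension.

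**Lemma 1.1.** *The function field of $X$ has an extension of cohomological dimension at most one, each finitely generated subextension of which lies in the function field of a tower over $X$.*

*Proof.* We use Merkurjev's construction. Given a field $F$, consider all varieties $R_{E/F}SB(A)$, where $E/F$ is finite and $A$ is a central simple $E$-algebra. Let $F'$ be the direct limit of the function fields of their finite products. The extension $F'/F$ is regular, and $E\otimes_FF'$ splits $A$.

Iterate this, starting from the function field of $X$, and take the union. Every finite extension of the union has trivial Brauer group. A finitely generated subextension involves only finitely many Weil restrictions, and Hironaka's theorem provides the smooth projective models. ∎

For a variety $Y$ over $F$, let $N(Y)\subset F^*$ be the group generated by the norms from the residue fields of the closed points of $Y$. If $Y$ is smooth and projective, the points of any dense open subset suffice, by Weil reciprocity on a curve through a given point.

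**Lemma 1.2.** (a) *If the generic fibre of a fibration $W\to X$ has property (P), then so does the fibre over any point above which the fibration is smooth.*

(b) *If $Y/F$ has property (P) and $\operatorname{cd}F\le2$, then $N(Y)=F^*$.*

*Proof.* (a) Let $x\in X(K)$ be such a point, with $\operatorname{cd}K\le1$. Extend $x$ to a $K[[t]]$-point whose generic point maps to that of $X$. The Puiseux field $K'=\bigcup_mK((t^{1/m}))$ has the same absolute Galois group as $K$. The specialization map from $CH_0$ of the fibre over $K'$ to $CH_0(W_x)$ preserves degrees, and it is surjective by Hensel's lemma. The assertion follows.

(b) By Lemma 1.1, there is a tower $V_r\to\dots\to V_0=\operatorname{Spec}F$ such that $Y$ has a zero-cycle of degree one over $F(V_r)$. The same then holds over the residue fields of the closed points of a dense open subset of $V_r$. Hence $N(V_r)\subset N(Y)$.

Izquierdo and Lucchini Arteche [19, Main Theorem] prove that $N(Z)=F'^*$ for every homogeneous space $Z$ of a connected linear group over a field $F'$ with $\operatorname{cd}F'\le2$. Applying this to the closed fibres of $V_{j+1}\to V_j$ over a dense open set gives $N(V_{j+1})=N(V_j)$. Thus $N(V_r)=F^*$. ∎

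**Proposition 1.3.** *Let $\pi\colon W\to X$ be a fibration whose generic fibre has property (P). If $X$ has property (P), then so does $W$.*

*Proof.* We may work over a field $K$ with $\operatorname{cd}K\le1$, and we show that $\pi_*$ is bijective on $CH_0$. Choose $\Delta$ so that $\pi$ is smooth over $U$, and take $B=\emptyset$. By Lemma 1.2(a), the degree identifies $CH_0$ of each closed fibre over $U$ with $\mathbb Z$. We obtain a surjection $\sigma\colon Z_0(U)\to CH_0(W)$ such that $\pi_*\sigma(z)$ is the class of $z$. By (1), it suffices to prove $\sigma(\partial\gamma)=0$ for a chain $\gamma=(C,\phi,f)$ with $C$ connected.

Put $\Xi=\phi^{-1}(\Delta)$, and let $Y$ be the pull-back of $W$ to the generic point of $C$. Call a finite extension $E/K(C)$ *good* if $Y_E$ has a zero-cycle of degree one. Suppose that $f=N_{E/K(C)}(b)$, where $E$ is good and $b$ is a unit above $\Xi$. Each closed point of $Y_E$ defines a curve mapping to $W$, and $b$ has a principal divisor on it. An integral combination of these divisors represents $\sigma(\partial\gamma)$, which is therefore zero. We shall reduce to this case.

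Let $K_1$ be the field of constants of $C$. By Tsen's theorem, $K'(C)$ is good for some finite extension $K'/K_1$, say of degree $e$. For $Q\in\Xi$, write $f(Q)$ as the norm of an element of $K'\otimes_{K_1}K(Q)$. This is possible since $\operatorname{cd}K\le1$. The solutions are Zariski dense in the norm equation, so we may choose one that generates the algebra.

Lift the characteristic polynomials of these elements to a monic polynomial over the semi-local ring of $C$ at $\Xi$, with constant term $(-1)^ef$. It defines a cover of $C$ that is étale over $\Xi$, and its root is a unit above $\Xi$ with norm $f$. Passing to the components of this cover, we may assume that $K'$ embeds over $K_1$ in $K(Q)$ for all $Q\in\Xi$. Then $E_0=K(C)\otimes_{K_1}K'$ is a product of good fields, and it has a place $w_Q$ of local degree one above each $Q$.

By Lemma 1.2(b), we have $f=\prod_{j\ge0}N_{E_j/K(C)}(b_j)$, where $b_0=1$ and the $E_j$ with $j\ge1$ are good. Let $w$ be a place of $E_j$ above $Q$, with $j\ge1$. The algebra $E_0\otimes E_j$ has a place $w'$ above $w_Q$ and $w$ with the same completion as $w$. Choose $c\in(E_0\otimes E_j)^*$ with valuation $w(b_j)$ at $w'$ and valuation zero at the other places above $\Xi$. Divide $b_j$ by the norm of $c$ to $E_j$, and multiply $b_0$ by its norm to $E_0$. The product of norms is unchanged.

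After doing this for all $j$ and $w$, the $b_j$ with $j\ge1$ are units above $\Xi$. So is $b_0$, except possibly at the places $w_Q$. Since $f$ is a unit at $Q$, the element $b_0$ is a unit at $w_Q$ too. ∎

**Proposition 1.4.** *A smooth projective variety birational to one of the varieties listed in Corollary 0.2 has property (P).*

*Proof.* Let $\operatorname{cd}K\le1$. In case 1, the homogeneous space has points over every finite extension $K'/K$, and the $K'$-points of the group act transitively on them [33, III.2]. The group is quasi-split over $K'$, so R-equivalence on its $K'$-points is trivial [10]. This gives (P).

Case 2 is [7, Theorem A]. In case 3, let $x_0$ be the rational point. The line joining $x_0$ to a general closed point $x$ is transversal to the hypersurface. By Bertini's theorem, $x$ and $x_0$ lie on a smooth cubic surface over $K(x)$, and case 2 applies. ∎

For the rest of this section, $k$ is a number field and $\pi\colon W\to X$ is as in Theorem 0.5, with $\dim X\ge1$. Choose $\Delta$, with components $\Delta_i$, so that $\pi$ is smooth over $U=X\setminus\Delta$. Choose also a connected finite étale cover $U'\to U$, which may be trivial.

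By [17], the fibre over the generic point of $\Delta_i$ has a component of multiplicity one. Hence there are a smooth dense open set $\Delta_i^\circ\subset\Delta_i$, disjoint from the other components, and a connected Galois étale cover $\Delta_i'\to\Delta_i^\circ$ with the following property. The pull-back to $\Delta_i'$ of the smooth locus of $\pi$ contains an open subscheme whose fibres over $\Delta_i'$ are geometrically integral. Let $G_i$ be the group of this cover, and put
$$B=\Delta\setminus\bigcup_i\Delta_i^\circ,\qquad G=\bigoplus_iG_i^{\mathrm{ab}}.$$
Fix an integer $n\ge2$ that kills $G$ and such that every fibre over a field-valued point of $U$ has a closed point of degree dividing $n$. It exists because these fibres are projective of bounded degree.

For a chain $\gamma=(C,\phi,f)$ on $X_v$, define
$$\rho(\gamma)=\sum_i\ \sum_{Q\in\phi^{-1}(\Delta_i^\circ)}\operatorname{ord}_Q(\phi^*\Delta)\,\operatorname{rec}_Q\big(f(Q)\big)\ \in G.\tag{2}$$
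Here $\operatorname{rec}_Q\colon k_v(Q)^*\to G_i^{\mathrm{ab}}$ is the local reciprocity map of the $G_i$-torsor $\Delta_i'$ at $Q$. The map $\rho$ is additive.

We need three more definitions.

- A zero-cycle on $U_v$, or on a curve mapping to $U_v$, is *liftable* if its multiplicity at each point is divisible by the index of the fibre of $\pi$ at that point. Multiples of $n$ are liftable. By the Lang–Weil estimates, a given $z\in Z_0(U)$ is liftable at almost all places.
- A cycle $z\in Z_0(U)$ is *even* if, for each real $v$, its real points have even total multiplicity on each connected component of $U(k_v)$. The even cycles form a subgroup of finite index.
- A point $x\in U(L)$ is *admissible* if $W_x$ has points over all completions of $L$ and the fibre $U'_x$ is connected.

Finally, recall that Hilbert's irreducibility theorem on an affine space is compatible with weak approximation, and with strong approximation away from one place [13].

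## 2. The proofs.

We keep the notation just introduced, and begin with the case of a curve.

**Lemma 2.1.** *Let $\Gamma\subset X$ be a smooth projective geometrically connected curve which meets each $\Delta_i$ transversally in a single closed point $Q_i\in\Delta_i^\circ$. Assume that $U'$ stays connected over $\Gamma\cap U$, and that $\Delta_i'$ stays connected over $Q_i$. Let $z$ be a divisor on $\Gamma\cap U$. For each place $v$, let $(\Gamma_v,g_v)$ be a chain, with $g_v=1$ for almost all $v$. Assume that each $z+\operatorname{div}g_v$ is liftable and that $\sum_v\rho(\Gamma_v,g_v)=0$. Then $z$ is linearly equivalent to a difference of two admissible closed points.*

*Proof.* Put $Q=\sum Q_i$ and $K_i=k(Q_i)$. Let $L_i/K_i$ be the Galois extension, with group $G_i$, defined by $\Delta_i'$. Fix an effective divisor $D\neq0$ on $\Gamma\cap U$. We show that $z+rD$ is linearly equivalent to an admissible closed point for all sufficiently divisible $r$. Applying this to $z$ and to $0$ proves the lemma.

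*Step 1: the local divisors.* Fix $v$. Write $z+\operatorname{div}g_v=\sum_jp_{j*}y_j$, a nonempty sum in which the $p_j\colon C_j\to\Gamma_v$ are finite covers by smooth curves that factor through $W$, and the $y_j$ are supported above $U$.

For large $r'$, take a general $h_j\in H^0(C_j,y_j+r'p_j^*D)$ with value $1$ above $Q$. The effective divisor $y_j+r'p_j^*D+\operatorname{div}h_j$ is reduced and avoids any given finite set. Its geometric points have distinct images in $\Gamma$, because the pairs of points in a fibre of $p_j$ form a one-parameter family and each pair imposes two conditions.

Put $g_v'=g_v\prod_jN_{p_j}(h_j)$ and $r=r'\sum_j\deg p_j$. Then $g_v'$ and $g_v$ agree on $Q$. The divisor $z+rD+\operatorname{div}g_v'$ is effective and reduced, and the fibre of $\pi$ at each of its points has a rational point.

*Step 2: the bad places.* Choose a finite set $S$ of places, independent of $r$, which contains the archimedean places and those with $g_v\ne1$. We take it so large that the following hold over $\mathcal O_S$.

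- The curve $\Gamma$ has a smooth projective model $\mathcal G$ mapping to a model of $X$.
- The inverse image of $\Delta$ in $\mathcal G$ is $\coprod_i\operatorname{Spec}\mathcal O_{K_i,S}$. It is disjoint from the closures of $z$ and $D$, and the extensions $L_i/K_i$ are unramified.
- Let $\bar x$ be a point of $\mathcal G$ with values in a finite field. If $\bar x$ lies off $\Delta$, or on a prime of $K_i$ that splits completely in $L_i$, then the smooth locus of $\pi$ has a rational point above $\bar x$.

The last condition follows from the Lang–Weil estimates and the choice of $\Delta_i'$.

Choose a finite place $v_0\notin S$ that splits completely in all the $L_i$. Take $r$ as in Step 1 for all $v\in S$, and so large that $H^0(\mathcal G,z+rD)\to\prod_i\mathcal O_{K_i,S}$ is surjective and $z+rD-Q$ is very ample.

*Step 3: the values at $Q_i$.* We claim that there is $a_i\in K_i^*$ with the following properties. It is arbitrarily close to $g_v(Q_i)$ for $v\in S$. It is integral outside $S\cup\{v_0\}$. It is a unit at every prime outside $S$ that does not split completely in $L_i$.

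Let $w_0$ be a place of $K_i$ above $v_0$. Consider the monoid of idèles generated by $K_{i,w_0}^*$, the units outside $S$, and the nonzero local integers at the completely split primes outside $S$. Let $H$ be its closure in the idèle class group. The quotient of that group by $K_{i,w_0}^*$ is compact, so $H$ is a subgroup.

A character that kills $H$, composed with the norm from $L_i$, is trivial at a set of primes of $L_i$ of density one. It is therefore trivial. Hence $H$ contains the kernel of the Artin map of $L_i/K_i$. The idèle with components $g_v(Q_i)$ at $S$ and $1$ elsewhere lies in this kernel, because $\sum_v\rho(\Gamma_v,g_v)=0$. Its inverse thus lies in $H$, which proves the claim.

*Step 4: the global divisor.* The functions $g\in H^0(\Gamma,z+rD)$ with $g(Q_i)=a_i$ form an affine space. It has points close to $g_v'$ for $v\in S$, and integral points at all $v\notin S\cup\{v_0\}$. The variety of pairs consisting of such a section and a point of $U'$ above one of its zeros is an affine bundle over $U'\times_X\Gamma$, so it is irreducible.

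By strong approximation and Hilbert's theorem, we can choose $g$ close to $g_v'$ at $S$ and integral outside $S\cup\{v_0\}$, so that $x=z+rD+\operatorname{div}g$ is a closed point with $U'_x$ connected.

At the places above $S$, the fibre $W_x$ has points by the implicit function theorem. At any other place, consider the reduction $\bar x$ of $x$. If $\bar x$ lies on a prime $\mathfrak p$ of $K_i$, then $\mathfrak p\mid v_0$ or $\mathfrak p\mid a_i$. In both cases $\mathfrak p$ splits completely in $L_i$. Step 2 and Hensel's lemma now give a local point of $W_x$. ∎

The next lemma shows that the local hypotheses of Lemma 2.1 survive deformation of the curve.

**Lemma 2.2.** *Let $R=k_v$ with $v$ finite. Let $T$ be a smooth $R$-scheme, $t_0\in T(R)$, and $\mathcal C\subset X\times T$ a flat projective family of curves. Let $\mathcal D$ be a relative Cartier divisor on $\mathcal C$ disjoint from $\Delta$. Assume that $C_{t_0}$ is reduced and meets $\Delta$ in finitely many points, at which it is smooth. Let $f$ be a rational function on $C_{t_0}$ that defines a chain on its normalization. Assume that the Cartier divisor $\mathcal D_{t_0}+\operatorname{div}f$ is supported on the smooth locus and is liftable.*

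*Then, for every $t\in T(R)$ close to $t_0$ with $C_t$ smooth and disjoint from $B$, there is a chain $(C_t,g)$ such that $\mathcal D_t+\operatorname{div}g$ is liftable and $\rho(C_t,g)=\rho(C_{t_0},f)$.*

*Proof.* Étale maps are local homeomorphisms on $R$-points, so we may argue over the henselization of $T$ at $t_0$ and then spread out. By Hensel's lemma, $\mathcal D_{t_0}+\operatorname{div}f$ extends to a relative divisor $\mathcal E$ with liftable fibres.

The scheme $\mathcal N=\mathcal C\cap\Delta$ is finite and flat over $T$. It is a disjoint union of henselian local schemes $\mathcal N_Q$, one for each point $Q$ of $C_{t_0}\cap\Delta$, and $\mathcal N_Q$ is an $R(Q)$-scheme. Let $u$ be the unit on $\mathcal N$ equal to the constant $f(Q)$ on $\mathcal N_Q$. Use $u$ to trivialize $\mathcal O(\mathcal D-\mathcal E)$ along $\mathcal N$.

On the closed fibre, this rigidified line bundle is an $n$-th power. Indeed, $f$ generates the bundle, and $f/u$ is unipotent on $\mathcal N_{t_0}$. The Kummer sequence embeds the group of rigidified line bundles modulo $n$ in $H^2(\mathcal C,j_!\mu_n)$, where $j$ is the inclusion of $\mathcal C\setminus\mathcal N$. By proper base change, our bundle is an $n$-th power on the whole family.

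On $C_t$, this gives a function $g$, invertible along $\mathcal N_t$, such that $\mathcal D_t-\mathcal E_t+\operatorname{div}g$ is divisible by $n$ and $g/u$ is an $n$-th power on $\mathcal N_t$. In particular, $\mathcal D_t+\operatorname{div}g$ is liftable.

It remains to compute (2). If $Q\in B$, then $u=1$ on $\mathcal N_Q$, and the contribution of $\mathcal N_{Q,t}$ is zero. If $Q\in\Delta_i^\circ$, the $G_i$-torsor is constant on $\mathcal N_Q$, which has degree $\operatorname{ord}_Q\Delta$ over $T\otimes_RR(Q)$. The norm compatibility of the reciprocity maps shows that the contribution is $\operatorname{ord}_Q(\Delta)\operatorname{rec}_Q(f(Q))$. ∎

Now fix $z\in Z_0(U)$. Put $X_1=X\times\mathbb P^3$ and $d=\dim X_1$. Pull back $W$, $U$, $\Delta$, $B$ and the covers to $X_1$, keeping their names. Identify $z$ with $z\times o$, where $o\in\mathbb P^3(k)$ is a fixed point.

Fix a projective embedding of $X_1$. Let $T_m$ be the affine space of $(d-1)$-tuples of sections of $\mathcal O(m)$ that vanish on the support of $z$, and let $\Gamma_t$ be the zero scheme of $t\in T_m$. Call $t$ *regular* if $\Gamma_t$ is a smooth curve that avoids $B$ and is transversal to $\Delta$. For large $m$, a general $t$ is regular [1].

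**Lemma 2.3.** *Let $v$ be finite, and let $\gamma$ be a chain on $X_v$ such that $z+\partial\gamma$ is liftable. For all large $m$, there is a nonempty open subset of $T_m(k_v)$ consisting of regular points $t$ for which some chain $(\Gamma_t,g)$ satisfies*
$$z+\operatorname{div}g\ \text{ is liftable},\qquad\rho(\Gamma_t,g)=\rho(\gamma).$$

*Proof.* Put $R=k_v$ and $\gamma=(C_0,\phi,f)$. We may discard the components on which $\phi$ is constant.

*Step 1: a nodal curve.* Embed $C_0$ in $\mathbb P^3\setminus\{o\}$, and hence in $X_1$. Let $\mathcal P\subset U_v$ consist of the points of $z$ and the images of the zeros and poles of $f$. For $P\in\mathcal P$, choose a smooth rational curve $C_P\subset P\times\mathbb P^3$ over $R(P)$ that passes through $o$ and through all points of $\phi^{-1}(P)$, and is not tangent to $C_0$. A general interpolating polynomial map of large degree provides such a curve. Then $C=C_0\cup\bigcup_PC_P$ is nodal. We call its nodes *old*.

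Let $y_P$ be the part of $z+\operatorname{div}f$ lying in $P\times\mathbb P^3$. Its degree $e_P$ over $R(P)$ is the multiplicity of $P$ in $z+\partial\gamma$. Extend $f$ to $C_P$ by a function with divisor $e_P\infty_P-y_P$, where $\infty_P$ is a further $R(P)$-point of $C_P$.

On the smooth locus of $C$, the divisor $z+\operatorname{div}f$ now equals $\sum e_P\infty_P$, which is liftable. At an old node $y$, the function $f$ has some order $a_y$ on $C_0$ and order $-a_y$ on the other branch.

*Step 2: a complete intersection.* For large $m$, take a general $(d-1)$-tuple $t_0$ of sections of $\mathcal I_C(m)$. Then $\Gamma_{t_0}=C\cup C'$, where $C'$ is smooth, has no component in $\Delta$, and meets $C$ in nodes that avoid any prescribed finite set (compare [28, §4]).

Indeed, Bertini's theorem applies away from $C$. Along $C$, the conormal sheaf is locally free of rank $d-1$. A general tuple generates it outside a reduced divisor of smooth points of $C$, where the corank is one. At such a point, $d-2$ of the equations define a smooth surface, and the last one defines a node on it.

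We make these *new* nodes avoid $\Delta$, the old nodes, and the supports of $z$ and $\operatorname{div}f$. Extend $f$ by $1$ on $C'$.

*Step 3: adjusting $f$ at the nodes.* Let $\widetilde\Gamma$ be the normalization of $\Gamma_{t_0}$. We first make an observation. Given finitely many points $P'\in\widetilde\Gamma$ above $U$ and values $b_{P'}\in R(P')^*$, there is a function $h$ with liftable divisor which takes these values and takes the value $1$ above $\Delta$.

To see this, use Lemma 1.2 and multiplicativity. We may assume that all the values but one are $1$, and that the remaining one is the norm of some $b\in R(w)^*$, where $w$ is a closed point of the fibre of $\pi$. Choose a finite cover of $\widetilde\Gamma$ that factors through $W$ and is étale at a point with image $w$ and residue field $R(w)$. Take a function on this cover with value $b$ at that point, and value $1$ at all other points above $\Delta$ or above the given points. Its norm is the required $h$.

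At each old node $y$, choose $\zeta_y\in\mathcal O_{C,y}$ with order $1$ on $C_0$ and order $n-1$ on the other branch. The Cartier divisor $Z_y=\{\zeta_y=0\}$ is isomorphic to $\operatorname{Spec}R(y)[s]/(s^n)$. It does not depend on $m$.

Choose a function $c$ on $\widetilde\Gamma$ with value $1$ above $\Delta$. We require that it have order $a_y$ on the branch $C_P$ at each old node $y$, and order zero on every other branch at every node. Then $fc^n/\zeta_y^{a_y}$ is a unit on both branches at an old node, and $fc^n$ is a unit on both branches at a new node. By the observation, we can multiply by a function $h$ so that all these units take the value $1$.

Put $f'=fc^nh$. The Cartier divisor
$$z-\sum_ya_yZ_y+\operatorname{div}f'$$
is supported on the smooth locus of $\Gamma_{t_0}$ and is liftable. Moreover $\rho(\Gamma_{t_0},f')=\rho(\gamma)$.

*Step 4: smoothing.* Put $Z=\coprod Z_y$. It is a finite local complete intersection, so the Hilbert scheme of $X_1$ is smooth at $Z$. For large $m$, the pairs $(t,Z')$ with $Z'\subset\Gamma_t$ form a vector bundle $T$ over a neighbourhood of $Z$ in the Hilbert scheme. On an étale neighbourhood of $(t_0,Z)$, the curves $\Gamma_t$ form a flat family, and $Z'$ splits into relative Cartier divisors $Z_y'$. So Lemma 2.2 applies with $\mathcal D=z-\sum a_yZ_y'$.

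We claim that $Z_y$ is a limit of reduced liftable subschemes. It is defined by $s^n=0$ on a smooth curve over $E=R(y)$ with local parameter $s$. The fibre $W_y$ has a point over an extension $E'/E$ of degree $e$ dividing $n$. Choose $n/e$ pairwise non-conjugate primitive elements $\theta_j$ of $E'/E$. For small $\delta\in E^*$, the points $s=\delta\theta_j$ form a reduced subscheme close to $Z_y$. Their residue field is $E'$, and their fibres have rational points by the implicit function theorem. This proves the claim.

Fix such a $Z'$ close to $Z$. By Bertini's theorem, a general $t_1$ close to $t_0$ with $Z'\subset\Gamma_{t_1}$ is regular. Lemma 2.2 gives a function $g$ on $\Gamma_{t_1}$ such that $z-\sum a_yZ_y'+\operatorname{div}g$ is liftable and $\rho(\Gamma_{t_1},g)=\rho(\gamma)$. Since each $Z_y'$ is liftable, so is $z+\operatorname{div}g$. A second application of Lemma 2.2, at $t_1\in T_m(R)$ with $\mathcal D=z$, gives the open set. ∎

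**Lemma 2.4.** *Let $v$ be real and let $z$ be even. For all large even $m$, there is a nonempty open subset of $T_m(k_v)$ consisting of regular points $t$ for which some chain $(\Gamma_t,g)$ has $z+\operatorname{div}g$ liftable and $\rho(\Gamma_t,g)=0$.*

*Proof.* Pair off the real points of odd multiplicity in $z$ within the components of $U(\mathbb R)\subset X_1(\mathbb R)$. Choose disjoint closed balls in $U(\mathbb R)$, each containing one pair and no other point of $z$. Inside each ball, choose a circle through the pair which is the transversal zero set of a smooth map to $\mathbb R^{d-1}$.

Let $q$ be a positive definite quadratic form in the projective coordinates that vanishes at no point of $z$. By the Stone–Weierstrass theorem, these smooth maps can be approximated in the $C^1$ topology by maps $t/q^{m/2}$ with $t\in T_m(\mathbb R)$. Multiplying by powers of $q$, we may take $m$ to be any large even integer. For $t$ in a nonempty open set, each pair then lies on a connected component of $\Gamma_t(\mathbb R)$ contained in its ball. Shrink this open set to its regular points.

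The same approximation theorem gives a function $g$ on $\Gamma_t$ with simple zeros at the paired points and no other real zeros or poles. We may take $g$ positive outside these components and invertible along $\Delta$. All real points have even multiplicity in $z+\operatorname{div}g$, so this divisor is liftable. Since $g$ is positive at the real points of $\Delta$, we have $\rho(\Gamma_t,g)=0$. ∎

We can now state the precise form of the fibration theorem.

**Theorem 2.5.** *Let $z\in Z_0(U)$ be even. For each finite place $v$, let $\gamma_v$ be a chain on $X_v$, empty for almost all $v$, such that $z+\partial\gamma_v$ is liftable. If $\sum_v\rho(\gamma_v)=0$, then $z$ is rationally equivalent to $[x]-[x']$, where $x$ and $x'$ are admissible points.*

*Proof.* Take $m$ large and even. Lemmas 2.3 and 2.4 give open subsets of $T_m(k_v)$ at the real places and at the places where $\gamma_v$ is nonempty.

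The pairs consisting of $t\in T_m$ and a point of $\Delta_i'$ above $\Gamma_t$ form a vector bundle over $\Delta_i'$. This bundle is irreducible, and it is dominant and generically finite over $T_m$. Also, $U'$ stays connected over a general $\Gamma_t$, by Bertini's theorem applied to each geometric component of $U'$.

Hilbert's theorem with weak approximation therefore gives $t\in T_m(k)$ in all these open sets such that $\Gamma_t$ satisfies the assumptions of Lemma 2.1. Take for $g_v$ the functions given by Lemmas 2.3 and 2.4, and take $g_v=1$ at the remaining places. Apply Lemma 2.1 on $X_1$ and project to $X$. ∎

*Proof of Theorem 0.5.* Shrink $U$ to the complement of a divisor, and take $U'=U$. The classes $[x]$ in the statement lie in $\mathcal L$. Let $\mathcal Z$ be the group of even cycles on $U$ whose class lies in $\mathcal L$. Its image has finite index in $\mathcal L$.

By (1), every $z\in\mathcal Z$ admits chains $\gamma_v$, empty for almost all $v$, with $z+\partial\gamma_v$ liftable. The pairs $(z,\sum_v\rho(\gamma_v))$ obtained in this way form a subgroup of $\mathcal Z\times G$ that maps onto $\mathcal Z$. Hence the cycles $z$ for which the sum can be made zero form a subgroup of index at most $|G|$. Theorem 2.5 applies to them. ∎

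**Proposition 2.6.** *Let $W_r\to\dots\to W_0=X$ be a tower over a number field. Then*
$$CH_0(X)/\pi_*CH_0(W_r)\longrightarrow\prod_vCH_0(X_v)/\pi_*CH_0(W_{r,v})$$
*has finite kernel, where $\pi$ is the composite map.*

*Proof.* Let $\mathcal L_j\subset CH_0(W_j)$ be the group of classes that come from $W_r$ at every place. Since $\mathcal L_r=CH_0(W_r)$, it suffices to show that $\mathcal L_{j+1}\to\mathcal L_j$ has finite cokernel.

The generic fibre of $W_r\to W_j$ is rationally connected by [17]. It has property (P) by Propositions 1.3 and 1.4. Choose a dense open set of $W_j$ over which this map is smooth and the fibres of $W_{j+1}\to W_j$ are Weil restrictions of Severi–Brauer varieties. By Theorem 0.5, it is enough to lift the classes $[x]$, where $x$ is an $L$-point of this open set and $W_{r,x}$ has points everywhere locally.

The variety $W_{j+1,x}$ also has points everywhere locally. By the Hasse principle for the Brauer group, it has an $L$-point $y$ and is $L$-rational. Over each completion of $L$, the point $y$ is therefore rationally equivalent to the image of a point of $W_{r,x}$. So $[y]$ lies in $\mathcal L_{j+1}$ and maps to $[x]$. ∎

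*Proof of Theorem 0.1 and Corollary 0.2.* We may assume $\dim X\ge1$. Let $z_0$ be a zero-cycle of degree one, and let $\eta$ be the generic point of $X$. By (P) and Lemma 1.1, there is a tower $\pi\colon W_r\to X$ such that $\eta$ and $z_0$ are rationally equivalent over $k(W_r)$.

Spreading out this equivalence gives $\pi_*[w]=[k(w):k]\,z_0$ for all closed points $w$ of a dense open subset of $W_r$. Hence $\pi_*CH_0(W_r)\subset\mathbb Zz_0$. The group $\text{Ш}\,CH_0(X)$ consists of classes of degree zero, so it meets $\mathbb Zz_0$ trivially. It therefore embeds in the finite kernel of Proposition 2.6. The corollary follows from Propositions 1.3 and 1.4. ∎

We turn to cubic hypersurfaces. Here a single fibration replaces the tower, and the obstruction in $G$ can be computed. Until the end of the proof of Theorem 0.3, $X$ is as in that theorem.

**Lemma 2.7.** *There are a point $x_0\in X(k)$, a fibration $W\to X$ as in Theorem 0.5, and a choice of $\Delta$ and $U'$, such that $[x]=[L:k]\,x_0$ in $CH_0(X)$ for every admissible point $x\in U(L)$.*

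*Proof.* The monodromy group of a Lefschetz pencil on a smooth cubic threefold is the full Weyl group $\mathfrak W$ of type $E_6$, since the vanishing cycles generate the root lattice. A general point of $X$ lies on the base curve of such a pencil on a threefold section. As $X(k)$ is dense [21], we can choose $x_0\in X(k)$ so that the Galois group acts as $\mathfrak W$ on the Picard lattice $\Lambda$ of the generic surface section through $x_0$.

This action is unchanged over the function field of that section. So the same holds for the generic surface section through $x_0$ and the generic point $\eta$ of $X$. These sections are parametrized by a Grassmannian over $F=k(X)$. Hilbert's theorem over $F$ gives a smooth cubic surface $\Sigma\subset X_F$ through $x_0$ and $\eta$ with Galois group $\mathfrak W$.

Let $\mathsf T$ be the Néron–Severi torus of $\Sigma$. Consider the universal torsor over $\Sigma$ that is trivial at $x_0$, and take its fibre at $\eta$. Let $W\to X$ be a fibration whose generic fibre is a smooth compactification of this $\mathsf T$-torsor. Choose $U$ so that all these objects spread out over it, and let $U'\to U$ be the $\mathfrak W$-cover.

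Let $x\in U(L)$ be admissible. The torsor at $x$ has points everywhere locally, so its class lies in $\text{Ш}^1(L,\mathsf T_x)$. Since $U'_x$ is connected, the splitting group of $\mathsf T_x$ is $\mathfrak W$. By Tate–Nakayama duality and [32, §2], the dual of $\text{Ш}^1(L,\mathsf T_x)$ embeds in the group of classes in
$$H^2(\mathfrak W,\Lambda)=H^1(\mathfrak W,\Lambda\otimes\mathbb Q/\mathbb Z)$$
that vanish on all cyclic subgroups.

This group is zero, as in Klyachko's theorem on generic tori. Indeed, let $s_j(t)=t+(t\cdot\alpha_j)\alpha_j$ be the simple reflections. A cocycle $c$ that is a coboundary on each $\langle s_j\rangle$ satisfies $c(s_j)=\alpha_j\otimes a_j$ for some $a_j\in\mathbb Q/\mathbb Z$. The roots $\alpha_j$ are linearly independent, so there is $t\in\Lambda\otimes\mathbb Q/\mathbb Z$ with $t\cdot\alpha_j=a_j$ for all $j$. Then $c$ is the coboundary of $t$.

Thus the torsor at $x$ is trivial. The characteristic map $A_0(\Sigma_x)\to H^1(L,\mathsf T_x)$ sends $x-x_0$ to the class of this torsor, up to sign [11]. This map is injective for every geometrically rational surface with a rational point [7]. Hence $x$ and $x_0$ are rationally equivalent on $X_L$. ∎

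Fix these data. Let $M\subset G$ be the subgroup generated by the elements $\rho(\gamma)$, where $\gamma$ is a chain at a finite place with $\partial\gamma=0$. A character $\lambda$ of $G$ defines classes $\chi_i\in H^1(\Delta_i^\circ,\mathbb Q/\mathbb Z)$.

**Lemma 2.8.** *If $\lambda$ vanishes on $M$, then the $\chi_i$ are the residues of a class $\beta\in\operatorname{Br}U$.*

*Proof.* Consider a family of smooth curves in $X$ over a smooth variety $T$, whose members avoid $B$ and are transversal to $\Delta$. Let $\tau\in H^1(T,\mathbb Q/\mathbb Z)$ be the corestriction of the $\chi_i$ along the intersection with $\Delta$. We claim that $\tau=0$.

Let $t$ be a closed point of $T$, let $w$ be a finite place of $k(t)$, and let $c\in k(t)_w^*$. The curve at $t$, taken over $k(t)_w$ with the constant function $c$, is a chain $\gamma$ with $\partial\gamma=0$. The value $\lambda(\rho(\gamma))$ is the local pairing of $\tau(t)$ with $c$. So $\tau(t)$ vanishes at all finite places, and hence vanishes. This holds for all $t$, so $\tau=0$ by Hilbert's theorem.

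First apply this to plane sections. Let $T$ be the space of $(\dim X-1)$-tuples of linear forms, and let $\mathcal C\subset T\times X$ be the incidence variety. It is smooth over $X$ and proper over $T$. Regard $\chi=(\chi_i)$ as an element of the Gersten complex of $X$. Its boundary is supported on the components $B_j$ of $B$ of codimension two.

Pull $\chi$ back to $\mathcal C$ and push it forward to $T$. The result is $\tau=0$, and both operations commute with boundaries [29]. A general plane section through a general point of $B_j$ meets $B$ only at that point. Hence the inverse images of the $B_j$ map birationally onto distinct divisors of $T$. It follows that $\chi$ has boundary zero.

By [4], $\chi$ therefore defines a class in $H^3_\Delta(X,\mathbb Q/\mathbb Z(1))$. Let $\theta$ be its image in $H^3(X,\mathbb Q/\mathbb Z(1))$. By the localization sequence, it suffices to prove $\theta=0$.

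Now use the variety $\mathcal F$ of lines on $X$, which is smooth and geometrically connected. A general line is free, so it avoids $B$ and is transversal to $\Delta$ [20, II.3]. The universal line defines a map
$$H^3(X,\mathbb Q/\mathbb Z(1))\longrightarrow H^1(\mathcal F,\mathbb Q/\mathbb Z).\tag{3}$$
On a dense open subset of $\mathcal F$, the image of $\theta$ is the class $\tau$ of this family. So (3) kills $\theta$.

Over $\bar k$, the map (3) is injective. If $\dim X\ge4$, its source is zero. If $\dim X=3$, the corresponding map with integral coefficients is an isomorphism [6]. So $\theta$ vanishes over $\bar k$.

We have $H^3(k,\mathbb Q/\mathbb Z(1))=0$ and $H^1(X_{\bar k},\mathbb Q/\mathbb Z)=0$. Also $H^2(X_{\bar k},\mathbb Q/\mathbb Z(1))=(\mathbb Q/\mathbb Z)h$, where $h$ is the hyperplane class. The Hochschild–Serre spectral sequence gives $\theta=\psi\cup h$ for some $\psi\in H^1(k,\mathbb Q/\mathbb Z)$. The image of this class under (3) is the pull-back of $\psi$ to $\mathcal F$. As $\mathcal F$ is geometrically connected, $\psi=0$. ∎

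*Proof of Theorem 0.3.* Represent a class of $\text{Ш}\,CH_0(X)$ by a cycle $z$ on $U$. We first make $z$ even.

For real $v$, the cycle $z$ has even total multiplicity on each component of $X(k_v)$ [9]. Two components of $U(k_v)$ in the same component of $X(k_v)$ are joined by a sequence of components, adjacent along smooth real points of $\Delta$. Near such a point, choose a $k$-curve that crosses $\Delta$ transversally. By the Stone–Weierstrass theorem and weak approximation, this curve carries a $k$-rational function, invertible along $\Delta$, which is negative on a small arc around the crossing and positive on the rest of its real loci, apart from simple zeros at the ends of the arc. Adding its divisor to $z$ changes the parity on the two adjacent components only. After finitely many such steps, $z$ is even.

For each character $\lambda$ of $G/M$, choose a class $\beta_\lambda$ as in Lemma 2.8. Let $S$ be a finite set of finite places such that, at every other finite place, $z$ is liftable and all $\beta_\lambda(z)\in\operatorname{Br}k$ have invariant zero. By (1), for $v\in S$ there is a chain $\gamma_v=(C,\phi,f)$ with $z+\partial\gamma_v=0$.

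Apply the reciprocity law on $C$ to the class $(f)\cup\phi^*\beta_\lambda\in H^3(k_v(C),\mathbb Q/\mathbb Z(2))$. The points above $B$ contribute nothing, since $f=1$ there. We get
$$\lambda(\rho(\gamma_v))=\pm\operatorname{inv}_v\beta_\lambda(z),$$
with a sign that does not depend on $v$. The real invariants of $\beta_\lambda(z)$ vanish because $z$ is even. Global reciprocity then gives $\sum_{v\in S}\lambda(\rho(\gamma_v))=0$ for all $\lambda$, so $\sum_{v\in S}\rho(\gamma_v)\in M$.

By adding chains with zero boundary at finitely many places, we can make this sum zero. Theorem 2.5 and Lemma 2.7 show that $z$ is rationally equivalent to a multiple of $x_0$. Since $z$ has degree zero, its class is zero. ∎

We end with the consequences for the full group $A_0(X)$.

**Corollary 2.9.** *Let $X$ be as in Theorem 0.1, and assume that it is rationally connected. Let $\ell$ be a prime. If the $\ell$-primary part of $A_0(X_v)$ is finite for all $v\mid\ell$, then the $\ell$-primary part of $A_0(X)$ is finite. The hypothesis holds if $X$ has good, separably rationally connected reduction at these places.*

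*Proof.* The groups $A_0(X)$ and $A_0(X_v)$ have finite exponent. By [22], $A_0(X_v)$ vanishes at the places of good, separably rationally connected reduction, and hence at almost all places. It is finite at the archimedean places [9]. For finite $v\nmid\ell$, its $\ell$-primary part is finite by the theorem of Saito and Sato [30], applied to an alteration of degree prime to $\ell$ provided by Gabber's theorem. Now use Theorem 0.1. ∎

*Proof of Corollary 0.4.* (a) The group $A_0$ of a cubic surface with a rational point is killed by $6$. By the argument of Proposition 1.4, so is $A_0(X)$. At the places of good reduction, $A_0(X_v)=0$ [25]. Apply Corollary 2.9 with $\ell=2$ and $\ell=3$.

(b) Madore [26] proves that $A_0$ vanishes for smooth cubic hypersurfaces of dimension at least $10$ over a $p$-adic field. It also vanishes over $\mathbb C$. Apply Theorem 0.3.

(c) Injectivity is Theorem 0.3. Projection from the line makes $X$ birational to a conic bundle over a projective space. By [18], the only obstruction to realizing a family of local classes by a global one is the Brauer–Manin obstruction, since the groups $A_0$ involved have finite exponent. This obstruction vanishes for classes of degree zero, because $\operatorname{Br}X=\operatorname{Br}k$. ∎
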